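\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[square]{natbib}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\alloc}{\mathcal{A}}
\newcommand{\pay}{\mathbf{p}}

\title{Logarithmic Subsidies for Non-Additive Goods and Chores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider dividing indivisible goods and chores among $n$ agents, with money used to remove envy, when no item changes the value of a bundle by more than one.
For additive utilities, one dollar per agent is known to be enough.
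For general monotone utilities, the best bounds so far are $O(\sqrt{n\log n})$ per agent by a non-constructive argument and $O(n)$ per agent in polynomial time.
We prove that $O(\log n)$ dollars per agent suffice, and we find the allocation deterministically in polynomial time from value queries.
The theorem covers monotone goods, monotone chores, and any mixture of the two.
It also allows items whose sign differs between agents, provided that utilities are additive on those items.
The total subsidy is $O(n\log n)$, against a lower bound of $n-1$.
We also show that, for objective goods and chores, one dollar each suffices if fewer than $n$ items of each kind may remain unallocated.
\end{abstract}

\section{Introduction}

An allocation is \emph{envy-free} if nobody would rather have someone else's share.
When items cannot be split, this may be impossible: one desirable item and two claimants already rule it out.
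The \emph{subsidy} model restores existence by letting an outside party pay each agent some money along with her bundle.
\citet{HalpernSh19} asked how much money is needed in the worst case when each item is worth at most one dollar.
A single good that everyone values at one forces a payment of one dollar to each of $n-1$ agents.

For additive utilities, this example is the worst one.
\citet{BrustleDiNa20} proved that one dollar per agent suffices for goods, and \citet{LuMaSu26} proved the same for any additive mixture of goods and chores.
\citeauthor{LuMaSu26} close by asking what survives without additivity, and in particular whether a constant per agent suffices for submodular or XOS utilities.

The known bounds beyond additivity are polynomial in~$n$.
\citet{BrustleDiNa20} obtained $2(n-1)$ per agent for monotone goods.
\citet{KawaseMaSu25} obtained $n-1$ per agent for doubly monotone utilities, where each agent regards each item as either a good or a chore.
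The best asymptotic bound is $O(\sqrt{n\log n})$ per agent.
It was proved by \citet{DupreSu26} for utilities that are all non-negative or all non-positive, which includes the two monotone cases.
Their proof is topological and does not give an efficient algorithm.
This leaves the following question.
\begin{quote}
\itshape
Without additivity, must the subsidy per agent grow polynomially with the number of agents?
\end{quote}

\subsection{Our Results}

We show that for goods and chores it need not.
Each agent~$i$ has a utility function $u_i\colon 2^M\to\mathbb{R}$ with $u_i(\emptyset)=0$ whose \emph{marginals} $u_i(S\cup\{e\})-u_i(S)$ lie in $[-1,1]$.
An item is an \emph{objective good} if all its marginals, for all agents, are non-negative.
It is an \emph{objective chore} if they are all non-positive.
Logarithms are in base~$2$, and $n\ge2$ throughout.

\begin{theorem}
\label{thm:main}
Let $M$ be partitioned into a set $G$ of objective goods, a set $Z$ of objective chores, and a set $M_0$ on whose subsets every $u_i$ is additive.
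Then there is an envy-free outcome $(\alloc,\pay)$ that allocates all items and satisfies
\[
0\le p_i\le 27\log n+3\qquad\text{for every agent } i.
\]
The upper bound improves to $9\log n+2$ if $Z=\emptyset$, and to $18\log n+3$ if $G=\emptyset$.
Given the partition and value oracles, the outcome can be computed deterministically in polynomial time.
\end{theorem}

Items of $M_0$ may be liked by some agents and disliked by others, so the class contains every instance considered by \citet{LuMaSu26}.
Taking $M=G$ gives all monotone utilities, including monotone submodular, XOS and subadditive ones.
Taking $M=Z$ gives all monotone chore instances.
In these two cases the total subsidy drops from $O(n^{3/2}\sqrt{\log n})$ to $O(n\log n)$.
Among polynomial-time algorithms it drops from $O(n^2)$ to $O(n\log n)$.
For monotone utilities, this answers two questions of \citet{DupreSu26}: whether their factor $\sqrt{\log n}$ can be removed, and whether their bound can be attained efficiently.

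We do not obtain a constant per agent, so the question of \citet{LuMaSu26} remains open by a logarithmic factor.
Our second result shows that this factor is spent entirely on the last few items.

\begin{theorem}
\label{thm:partial}
Suppose that $M_0=\emptyset$.
Then an envy-free outcome with $0\le p_i\le 1$ for all~$i$, which leaves at most $n-1$ goods and at most $n-1$ chores unallocated, can be computed in polynomial time.
\end{theorem}

\subsection{Technical Challenges and Overview}

The additive proofs bound the envy along a path by a telescoping sum over rounds of matchings.
Without additivity there is no such sum, and adding one item to each bundle can create a unit of envy on every edge of a long path.
We instead keep a partial outcome exactly envy-free at all times and control the difference between the largest and smallest payments.

Our basic step is a rotation.
A bundle enlarged by an unallocated item is offered together with the largest payment that causes no envy.
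Some agent is indifferent between this offer and what she holds.
If such indifferences close into a cycle, the agents can trade along it, and items are allocated without changing anyone's utility.
While at least $n$ items of one kind remain, such a cycle can always be created at no cost.
This gives Theorem~\ref{thm:partial}.

The difficulty begins when only $k<n$ items remain, since every available cycle may need more than $k$ of them.
We then move some payments by at most one dollar to create new indifferences.
We weight the bundles exponentially according to their payments, and allow each newly allocated item to disturb only an $O(1/k)$ fraction of the weight.
A lemma on rainbow cycles shows that this allowance is enough to close a cycle that uses each item at most once.
The total weight therefore grows by a factor of $\prod_{k<n}(1+O(1/k))=n^{O(1)}$, so the payments stay within $O(\log n)$ of each other.

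Goods and chores need different arguments.
For goods we raise payments and track the weight of the current bundles.
For chores we lower payments and track the weight of the enlarged bundles that could be offered next.

\subsection{Additional Related Work}

\paragraph{Fair Division with Subsidy}
One dollar per agent suffices for matroid rank functions~\citep{GokoIgKa24} and, more generally, for marginals in $\{0,1\}$~\citep{BarmanKrNa22}.
\citet{SarkarSa26} extended this to objective goods and chores with marginals in $\{0,1\}$ and $\{0,-1\}$.
When $n$ is a prime power, \citet{DupreFu25} proved a total bound of $O(n^{3/2}\sqrt{\log n})$ for arbitrary utilities.
Their theorem and those of \citet{DupreSu26} and \citet{KawaseMaSu25} also apply to non-monotone instances that Theorem~\ref{thm:main} does not cover.

\paragraph{Cycles and Unallocated Items}
Trading along cycles goes back to \citet{LiptonMaMo04}.
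\citet{BarmanKrNa22} extend a subsidized outcome one good at a time, and \citet{LuMaSu26} move bundle--payment pairs along indifference paths.
Changing prices until new indifferences appear is standard in assignment markets~\citep{DemangeGaSo86}.
Theorem~\ref{thm:partial} parallels the EFX allocations with fewer than $n$ unallocated goods of \citet{ChaudhuryKaMe21}, and the envy-free partial allocations of binary chores of \citet{TaoWuYu25}.
The idea of placing leftover goods through rainbow cycles is due to \citet{ChaudhuryGaMe21}, who study a different extremal problem.
Our potentials follow the multiplicative weights method~\citep{AroraHaKa12}.

\paragraph{Short Directed Cycles}
\citet{CaccettaHa78} conjectured that a digraph on $V$ with minimum out-degree $r$ has a cycle of length at most $\lceil |V|/r\rceil$.
\citet{ChvatalSz83} proved this up to an additive constant.
Seymour conjectured a colored version: a family of digraphs on $V$ whose out-degrees sum to at least $|V|$ at every vertex has a rainbow cycle~\citep[Section~6.1]{Sullivan06}.
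Lemma~\ref{lem:rainbow} proves a weighted form of this statement when the sums exceed $8|V|$.

\section{Preliminaries}
\label{sec:prelim}

Let $N=[n]=\{1,\dots,n\}$ be the set of agents, and write $S+e$ for $S\cup\{e\}$.
From now on, \emph{goods} are the items of $G$ and \emph{chores} are the items of $Z$.
An \emph{outcome} $(\alloc,\pay)$ consists of disjoint bundles $A_1,\dots,A_n\subseteq M$, which need not cover~$M$, and payments $\pay\in\mathbb{R}^n$.
Agent~$i$'s \emph{compensated utility} is $U_i\coloneqq u_i(A_i)+p_i$.
The outcome is \emph{envy-free} if
\[
U_i\ge u_i(A_j)+p_j\qquad\text{for all } i,j\in N.
\]
Its \emph{spread} is $\max_i p_i-\min_i p_i$.
Adding a constant to all payments preserves envy-freeness, so an outcome of spread at most~$R$ can be shifted to have payments in $[0,R]$.
We therefore allow negative payments during the construction.

The following result is needed only when $M_0\neq\emptyset$.

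\begin{theorem}[\citealp{LuMaSu26}]
\label{thm:additive}
For additive utilities with item values in $[-1,1]$, an envy-free outcome that allocates all items and has payments in $[0,1]$ exists and can be found in polynomial time.
\end{theorem}

\subsection{Safe Payments and Gaps}

\begin{definition}
Fix an envy-free outcome.
For $S\subseteq M$ and $i\in N$, the \emph{safe payment} of $S$ and the \emph{slack} of $i$ towards $S$ are
\[
\pi(S)\coloneqq\min_{h\in N}\bigl(U_h-u_h(S)\bigr),
\qquad
s(i,S)\coloneqq U_i-u_i(S)-\pi(S)\ge0.
\]
Let $d(x,y)$ be the distance from $x$ to $y$ in the complete digraph on $N$ in which the edge $i\to j$ has length $s(i,A_j)$.
The \emph{gap} from agent $x$ to $S$ is
\[
a(x,S)\coloneqq\min_{i\in N}\bigl(d(x,i)+s(i,S)\bigr)\ge0.
\]
\end{definition}

Thus $\pi(S)$ is the largest payment that can accompany $S$ without causing envy.
It depends on the outcome only through the compensated utilities.
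We have $\pi(A_j)=p_j$ for every~$j$, and $\min_i s(i,S)=0$ for every~$S$.
The bounds on the marginals give, for every good $g$ and chore $c$ outside~$S$,
\begin{equation}
\label{eq:monotone}
\pi(S)-1\le\pi(S+g)\le\pi(S),
\qquad
\pi(S)\le\pi(S+c)\le\pi(S)+1.
\end{equation}
It follows that, for every unallocated good or chore~$e$,
\begin{equation}
\label{eq:loop}
a(j,A_j+e)\le s(j,A_j+e)\le1.
\end{equation}
Indeed, for a good we have $U_j-u_j(A_j+e)\le p_j$ and $\pi(A_j+e)\ge p_j-1$.
For a chore we have $U_j-u_j(A_j+e)\le p_j+1$ and $\pi(A_j+e)\ge p_j$.

\subsection{Adjusting the Payments}

Call $\gamma\in\mathbb{R}^n$ \emph{admissible} if $\gamma_y-\gamma_x\le d(x,y)$ for all $x,y\in N$.
The zero vector is admissible.
By the triangle inequality, so are the vectors $x\mapsto d(y,x)$ and $x\mapsto -a(x,S)$, for any fixed $y$ and~$S$.
Admissibility is preserved by adding a constant and by taking coordinatewise minima and maxima.
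Every adjustment in this paper is built in this way.

\begin{lemma}
\label{lem:adjust}
If $\gamma$ is admissible, then $(\alloc,\pay+\gamma)$ is envy-free.
Mark the quantities of the new outcome with primes, and let $\Delta(S)\coloneqq\pi'(S)-\pi(S)$.
Then
\begin{align}
\Delta(S)&=\min_{i\in N}\bigl(\gamma_i+s(i,S)\bigr)=\min_{x\in N}\bigl(\gamma_x+a(x,S)\bigr),\label{eq:Delta}\\
a'(x,S)&=a(x,S)+\gamma_x-\Delta(S).\label{eq:newgap}
\end{align}
\end{lemma}

\begin{proof}
The new outcome is envy-free because $\gamma_j-\gamma_i\le d(i,j)\le s(i,A_j)$ for all $i,j$.
The first equality in~\eqref{eq:Delta} follows from the definition of~$\pi'$.
The second follows from $a(i,S)\le s(i,S)$ and $\gamma_i\le\gamma_x+d(x,i)$.
Next, $s'(i,S)=s(i,S)+\gamma_i-\Delta(S)$ and $\Delta(A_j)=\gamma_j$.
Summing along paths gives $d'(x,i)=d(x,i)+\gamma_x-\gamma_i$, and~\eqref{eq:newgap} follows.
\end{proof}

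\section{Structural Properties of Exchange Cycles}
\label{sec:structure}

In the next two subsections we fix an envy-free outcome, a non-empty set $J\subseteq N$, and distinct unallocated items $e_j$ for $j\in J$.
We write $S_j\coloneqq A_j+e_j$.
Cycles are directed and simple, and a loop counts as a cycle.

\subsection{Rotations}

The \emph{zero-gap graph} has vertex set $J$ and an edge $y\to j$ whenever $a(y,S_j)=0$.

\begin{lemma}
\label{lem:rotate}
Suppose that the zero-gap graph has a cycle.
Then it has a cycle, with vertex set $C$ say, for which the pairs $(S_j,\pi(S_j))$, $j\in C$, and $(A_j,p_j)$, $j\in N\setminus C$, can be assigned to the agents so that all compensated utilities are unchanged.
The resulting outcome is envy-free and has the same function~$\pi$.
\end{lemma}

We call this operation a \emph{rotation on $C$}.
It allocates exactly $|C|$ new items.

\begin{proof}
Form a multigraph on~$N$ with two kinds of directed edges.
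There is a \emph{plain} edge $i\to j$ if $s(i,A_j)=0$.
There is a \emph{special} edge $i\to j$ if $j\in J$ and $s(i,S_j)=0$.
Then $a(y,S_j)=0$ if and only if some possibly empty plain path from $y$ is followed by a special edge into~$j$.
A cycle of the zero-gap graph thus gives a closed walk containing a special edge.
Hence some cycle of the multigraph contains a special edge.
Let $C$ be the set of heads of the special edges on this cycle.
In their cyclic order, they form a cycle of the zero-gap graph.

For each edge $i\to j$ of the cycle in the multigraph, give agent $i$ the pair $(A_j,p_j)$ if the edge is plain, and $(S_j,\pi(S_j))$ if it is special.
All other agents keep their pairs.
Each agent has zero slack towards the bundle she receives, so the compensated utilities and $\pi$ are unchanged.
Every bundle comes with its safe payment, so there is no envy.
\end{proof}

\subsection{Closing a Cycle of Positive Gaps}

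A cycle of small gaps can be turned into a cycle of zero gaps by adjusting the payments.
We use a shortest cycle, which ensures that every item for which we adjust payments is actually allocated.

\begin{lemma}[Raising]
\label{lem:raise}
Let $z_j\ge0$ for $j\in J$.
Suppose that the digraph on $J$ with an edge $y\to j$ whenever $a(y,S_j)\le z_j$ has a cycle, and let $C$ be the vertex set of a shortest one.
Then
\[
\gamma_x\coloneqq\max\Bigl\{0,\ \max_{j\in C}\bigl(z_j-a(x,S_j)\bigr)\Bigr\}
\]
is admissible, and a rotation on $C$ is possible after $\gamma$ is added to the payments.
\end{lemma}

\begin{proof}
Admissibility follows from the rules of Section~\ref{sec:prelim}.
Since the cycle is shortest, its edges are the only edges inside~$C$.
Let $y\to j$ be one of them.
Then $\gamma_y=z_j-a(y,S_j)$, because this term is non-negative and the terms of the other vertices of $C$ are negative.
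We have $\gamma_x+a(x,S_j)\ge z_j$ for all~$x$, with equality at~$y$.
So $\Delta(S_j)=z_j$ by~\eqref{eq:Delta}, and~\eqref{eq:newgap} gives
\[
a'(x,S_j)=a(x,S_j)-z_j+\gamma_x.
\]
This is zero for $x=y$.
It is positive for all other $x\in C$, since they have $a(x,S_j)>z_j$.
The new zero-gap graph on $C$ is therefore exactly the chosen cycle.
Now apply Lemma~\ref{lem:rotate} with $C$ in place of~$J$.
\end{proof}

\begin{lemma}[Lowering]
\label{lem:lower}
Let $z_y\ge0$ for $y\in J$.
Suppose that the digraph on $J$ with an edge $y\to j$ whenever $a(y,S_j)\le z_y$ has a cycle, and let $C$ be the vertex set of a shortest one.
Then
\[
\gamma_x\coloneqq\min\Bigl\{0,\ \min_{y\in C}\bigl(d(y,x)-z_y\bigr)\Bigr\}
\]
is admissible, and a rotation on $C$ is possible after $\gamma$ is added to the payments.
Moreover, for every $S\subseteq M$,
\begin{equation}
\label{eq:lowerDelta}
\Delta(S)=\min\Bigl\{0,\ \min_{y\in C}\bigl(a(y,S)-z_y\bigr)\Bigr\}.
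\end{equation}
\end{lemma}

\begin{proof}
Admissibility follows as before.
Substituting $\gamma$ into the first expression in~\eqref{eq:Delta} and using $\min_i s(i,S)=0$ gives~\eqref{eq:lowerDelta}.
Again the edges of the cycle are the only edges inside~$C$.
If $y\to j$ is one of them, then $\Delta(S_j)=a(y,S_j)-z_y$ by~\eqref{eq:lowerDelta}.
Hence
\[
0\le a'(y,S_j)=\gamma_y+z_y\le0.
\]
So every edge of the cycle has gap zero, and $\gamma_y=-z_y$ for all $y\in C$.
If $x,j\in C$ and $x\to j$ is not an edge, then $a'(x,S_j)=a(x,S_j)-z_x-\Delta(S_j)>0$.
The new zero-gap graph on $C$ is exactly the cycle, and Lemma~\ref{lem:rotate} applies with $C$ in place of~$J$.
\end{proof}

\subsection{Rainbow Cycles}

The items added along a cycle must be distinct, so we treat them as colors.
Let $V$ be a finite set of vertices and $X$ a set of $k$ colors.
Suppose that a set $\Gamma_c(x)\subseteq V$ is given for each $x\in V$ and $c\in X$.
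A \emph{rainbow cycle} consists of distinct vertices $x_1,\dots,x_\ell$ and distinct colors $c_1,\dots,c_\ell$, with $\ell\ge1$, such that $x_{h+1}\in\Gamma_{c_h}(x_h)$ for all~$h$, where $x_{\ell+1}=x_1$.

\begin{lemma}
\label{lem:rainbow}
Let $w$ be a probability distribution on $V$ with positive weights.
If $\sum_{c\in X}w(\Gamma_c(x))>8$ for every $x\in V$, then there is a rainbow cycle.
\end{lemma}

The proof uses one classical count.
Call $(b_1,\dots,b_q)\in[k]^q$ a \emph{parking sequence} if, for every $h\in[k]$, at most $h$ of its entries are at most~$h$.
Under the substitution $b\mapsto k+1-b$, these are the parking functions of $q$ cars in $k$ spaces.
For $1\le q\le k$, their number is $(k+1-q)(k+1)^{q-1}$~\citep{KonheimWe66}.

\begin{proof}
The hypothesis forces $k\ge9$.
Let $\mu(x,y)$ be the number of colors $c$ with $y\in\Gamma_c(x)$.
For $b\in[k]$, put $L_b(x)\coloneqq\{y\in V:\mu(x,y)\ge b\}$.
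Then
\begin{equation}
\label{eq:layers}
\sum_{b=1}^k w(L_b(x))=\sum_{y\in V}w(y)\mu(x,y)>8\qquad\text{for all } x\in V.
\end{equation}
Set $T\coloneqq\lfloor(k+2)/4\rfloor$ and $\rho\coloneqq(2T-1)/k\le1/2$.
A uniformly random element of $[k]^{2T}$ is a parking sequence with probability
\begin{equation}
\label{eq:parking}
(1-\rho)(1+1/k)^{2T-1}\ge(1-\rho)(1+\rho)\ge3/4.
\end{equation}

\medskip\noindent\textbf{A one-player game.}
A token starts at $x$ and has a target~$z$, possibly equal to~$x$.
In each turn, a number $b\in[k]$ is drawn uniformly and independently.
The player may then leave the token at its current vertex~$v$ or move it to any vertex of $L_b(v)$.
She wins as soon as she makes a move that ends at~$z$.
Her optimal probability $r_t(x,z)$ of winning within $t$ turns satisfies $r_0=0$ and
\begin{equation}
\label{eq:game}
r_t(x,z)=\frac1k\sum_{b=1}^k r_{t,b}(x,z),
\qquad
r_{t,b}(x,z)=
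\begin{cases}
1&\text{if } z\in L_b(x),\\[2pt]
\max\limits_{y\in L_b(x)\cup\{x\}}r_{t-1}(y,z)&\text{otherwise.}
\end{cases}
\end{equation}
This probability is non-decreasing in~$t$.

\medskip\noindent\textbf{Two vertices that reach each other.}
We claim that $r_T(x,z)+r_T(z,x)>5/4$ for some $x,z\in V$, not necessarily distinct.
Suppose not.
Then, for every $t\le T$ and every non-empty $L\subseteq V$, symmetry gives
$\sum_{y,z\in L}w(y)w(z)r_t(y,z)\le\frac58w(L)^2$.
So some $y\in L$ satisfies
\begin{equation}
\label{eq:miss}
\sum_{z\in L}w(z)\bigl(1-r_t(y,z)\bigr)\ge\tfrac38\,w(L).
\end{equation}
Let $f_t\coloneqq\min_{x\in V}\sum_{z\in V}w(z)r_t(x,z)$.
Taking $L=V$ in~\eqref{eq:miss} shows that $f_T\le5/8$.

Now fix $1\le t\le T$, $x\in V$ and $b\in[k]$, and let $L=L_b(x)$.
If $L$ is non-empty, choose $y\in L$ satisfying~\eqref{eq:miss} for $t-1$.
If $L$ is empty, take $y=x$.
In both cases,
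\[
\sum_{z\in V}w(z)r_{t,b}(x,z)
\ge\sum_{z\in V}w(z)r_{t-1}(y,z)+\sum_{z\in L}w(z)\bigl(1-r_{t-1}(y,z)\bigr)
\ge f_{t-1}+\tfrac38\,w(L).
\]
Averaging over $b$ and using~\eqref{eq:layers} gives $f_t\ge f_{t-1}+3/k$.
Since $T\ge(k-1)/4$ and $k\ge9$, we get $f_T\ge 3T/k\ge2/3>5/8$.
This contradiction proves the claim.

\medskip\noindent\textbf{Coloring a cycle.}
Take $x$ and $z$ as in the claim, and draw $(b_1,\dots,b_{2T})$ uniformly.
Play optimally from $x$ to $z$ with the first $T$ numbers, and from $z$ to $x$ with the last~$T$.
Consider three events: the first game is won, the second game is won, and the sequence is a parking sequence.
By the claim and~\eqref{eq:parking}, their probabilities sum to more than~$2$.
So all three occur for some sequence.

For this sequence, the moves of the two games form a non-empty closed walk, and we extract a cycle from it.
Its edges come from distinct turns, and an edge used in turn~$t$ has $\mu\ge b_t\ge1$.
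Hence, for each~$h\ge0$, at most $h$ edges of the cycle have $\mu\le h$.
List the edges in non-decreasing order of~$\mu$.
The $h$-th edge is then available in at least $h$ colors, so distinct colors can be chosen greedily.
\end{proof}

\section{Proof of the Main Result}
\label{sec:main}

We first allocate goods and chores for as long as at least $n$ of a kind remain.
We then handle the remaining goods and the remaining chores separately.
Running times are treated in Section~\ref{sec:polytime}.

\subsection{Stage I: Abundant Items}

\begin{proposition}
\label{prop:abundant}
Given an envy-free outcome of spread at most $R$, we can allocate further goods and chores to obtain an envy-free outcome of spread at most $R+1$ in which fewer than $n$ goods and fewer than $n$ chores are unallocated.
\end{proposition}

\begin{proof}
Shift the payments into $[1,R+1]$.
We will keep them in $[0,R+1]$.

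\medskip\noindent\textbf{Chores.}
While at least $n$ chores are unallocated, we earmark a distinct unallocated chore $c_j$ for each bundle $A_j$.
Writing $S_j=A_j+c_j$, we maintain the invariant that $\pi(S_j)\ge1$ for all $j\in N$.
By~\eqref{eq:monotone}, it holds initially for any choice of earmarks.

In each round, add the admissible vector
\[
\gamma_x\coloneqq\max_{j\in N}\bigl(1-\pi(S_j)-a(x,S_j)\bigr)\le0
\]
to the payments.
By~\eqref{eq:Delta}, we have $\Delta(S_j)\ge1-\pi(S_j)$.
So $\pi'(S_j)\ge1$ for all~$j$, and~\eqref{eq:monotone} gives $p'_j\ge0$.
Let $J\coloneqq\{j:\pi'(S_j)=1\}$.
For any agent~$x$, let $j$ attain the maximum defining~$\gamma_x$.
By~\eqref{eq:newgap},
\[
0\le a'(x,S_j)=1-\pi'(S_j)\le0.
\]
Thus $j\in J$ and $a'(x,S_j)=0$.
In particular, $J$ is non-empty and every vertex of its zero-gap graph has an outgoing edge.
This graph has a cycle, and we rotate using Lemma~\ref{lem:rotate}.

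Each enlarged bundle has payment~$1$.
The other bundles keep their earmarks, even if they change hands.
If at least $n$ chores are still unallocated, we earmark fresh chores for the enlarged bundles.
The invariant holds for these bundles by~\eqref{eq:monotone}, and for the others because a rotation does not change~$\pi$.

\medskip\noindent\textbf{Goods.}
While at least $n$ goods are unallocated, add the admissible vector
\[
\gamma_x\coloneqq\min_{y\in N}\bigl(R+1-p_y+d(y,x)\bigr)
\]
to the payments.
We have $0\le\gamma_x\le R+1-p_x$, so the payments stay in $[0,R+1]$.
Let $J\coloneqq\{y:p'_y=R+1\}$.
For any set~$S$, equation~\eqref{eq:Delta} gives $\Delta(S)=\min_y(R+1-p_y+a(y,S))$.
If $y$ attains this minimum, then by~\eqref{eq:newgap},
\[
0\le a'(y,S)=p'_y-(R+1)\le0.
\]
So every set has gap zero from some agent of~$J$.
Choose distinct unallocated goods $e_j$ for $j\in J$.
Every vertex of the zero-gap graph has an incoming edge, so the graph has a cycle and we can rotate.
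By~\eqref{eq:monotone}, the enlarged bundles have payments in $[R,R+1]$.

Each round allocates at least one item, so both procedures terminate.
\end{proof}

Applying Proposition~\ref{prop:abundant} to the empty allocation with $R=0$ gives the outcome of Theorem~\ref{thm:partial}.

\subsection{Stage II: Sparse Goods}

Both remaining stages use the weight function
\[
\varphi(t)\coloneqq2^{\max\{0,\lceil t\rceil\}}.
\]
It is non-decreasing, equals $1$ for $t\le0$, and satisfies $\varphi(t)\ge2^t$ and $\varphi(t+1)\le2\varphi(t)$.

Both stages also use the following estimate.
Suppose that fewer than $n$ items are allocated in a sequence of rounds, and that a round which starts with $k$ items allocates $\ell\ge1$ of them.
For $K\ge1$, we have $1+K\ell/k\le\prod_{h=k-\ell+1}^{k}(1+K/h)$.
Therefore
\begin{equation}
\label{eq:product}
\prod_{\text{rounds}}\Bigl(1+\frac{K\ell}{k}\Bigr)
\le\prod_{h=1}^{n-1}\Bigl(1+\frac Kh\Bigr)
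\le\prod_{h=1}^{n-1}\Bigl(1+\frac1h\Bigr)^{K}=n^K.
\end{equation}

\begin{proposition}
\label{prop:goods}
Let $R\ge2$.
Given an envy-free outcome of spread at most $R$ with fewer than $n$ unallocated goods, we can allocate these goods to obtain an envy-free outcome of spread at most $R+9\log n$.
\end{proposition}

\begin{proof}
Shift the payments into $[-R,0]$.
We keep all payments at least $-R$ and bound the potential
\[
\Phi\coloneqq\sum_{j\in N}\varphi(p_j),
\]
which initially equals~$n$.
Consider a round that starts with a set $X$ of $k\ge1$ unallocated goods.
If all payments are negative, first raise them equally until the largest is~$0$.
This does not change~$\Phi$.

\medskip\noindent\textbf{Finding a cycle.}
Define
\[
V\coloneqq\{j:p_j>-1\}\ne\emptyset,\qquad
W\coloneqq\sum_{j\in V}\varphi(p_j)\le\Phi,\qquad
w(j)\coloneqq\varphi(p_j)/W\quad(j\in V).
\]
For $j\in V$ and $g\in X$, let $z_{j,g}$ be the largest $z\in[0,1]$ such that
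\begin{equation}
\label{eq:goodsthreshold}
w\bigl(\{y\in V:a(y,A_j+g)<z\}\bigr)\le8/k.
\end{equation}
It exists because the left-hand side is non-decreasing and left-continuous in $z$, and vanishes at~$0$.
Let
\[
\Gamma_g(j)\coloneqq\{y\in V:a(y,A_j+g)\le z_{j,g}\}.
\]
If some $z_{j,g}$ equals~$1$, then $j\in\Gamma_g(j)$ by~\eqref{eq:loop}, which is a rainbow cycle of length one.
Otherwise, maximality gives $w(\Gamma_g(j))>8/k$ for all $j$ and~$g$, and Lemma~\ref{lem:rainbow} provides a rainbow cycle.

Let $J\subseteq V$ be the vertex set of this cycle.
For $j\in J$, let $e_j$ be the color of the edge leaving~$j$, and put $S_j\coloneqq A_j+e_j$ and $z_j\coloneqq z_{j,e_j}$.
The reverse of the rainbow cycle is a cycle of the digraph in Lemma~\ref{lem:raise}.
We apply that lemma, adding $\gamma$ to the payments and rotating on a set $C\subseteq J$.
Let $\ell=|C|$.

\medskip\noindent\textbf{Bounding the potential.}
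We have $0\le\gamma_x\le1$ for every~$x$.
For $x\notin V$, the term $\varphi(p_x)$ therefore remains~$1$ when $\gamma$ is added.
For $x\in V$, the term at most doubles, and it changes only if $a(x,S_j)<z_j$ for some $j\in C$.
By~\eqref{eq:goodsthreshold}, adding $\gamma$ increases $\Phi$ by at most $8\ell W/k\le(8\ell/k)\Phi$.

The rotation replaces $p'_j$ by $\pi'(S_j)\in[p'_j-1,p'_j]$ for each $j\in C$, and then permutes the payments.
So it does not increase~$\Phi$.
Since $p'_j\ge p_j>-1$ for $j\in C$, the replaced payments exceed $-2\ge-R$.

By~\eqref{eq:product}, we have $\Phi\le n\cdot n^8$ after the last round.
All final payments thus lie in $[-R,9\log n]$.
\end{proof}

\subsection{Stage III: Sparse Chores}

A chore increases the payment that a bundle needs, so we add chores to bundles with low payments and make room by lowering payments.
An agent's payment can fall without creating any new indifference towards an enlarged version of her bundle.
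The potential is therefore defined on the enlarged bundles themselves.

\begin{proposition}
\label{prop:chores}
Let $R\ge2$.
Given an envy-free outcome of spread at most $R$ with fewer than $n$ unallocated chores, we can allocate these chores to obtain an envy-free outcome of spread at most $R+1+18\log n$.
\end{proposition}

\begin{proof}
We may assume that some chore is unallocated.
Shift the payments into $[0,R]$.
We keep all payments at most~$R$.
With $X$ denoting the current set of unallocated chores, we bound the potential
\[
\Psi\coloneqq\sum_{j\in N}\sum_{c\in X}\varphi\bigl(-\pi(A_j+c)\bigr).
\]
When all payments are non-negative, every term equals $1$ by~\eqref{eq:monotone}.
So initially $\Psi\le n^2$.
Consider a round that starts with $|X|=k\ge1$.
If all payments are positive, first lower them equally until the smallest is~$0$.
This does not change~$\Psi$.

\medskip\noindent\textbf{Finding a cycle.}
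Define
\[
V\coloneqq\{j:p_j<1\}\ne\emptyset,\qquad
W\coloneqq\sum_{j\in V}\varphi(-p_j),\qquad
w(j)\coloneqq\varphi(-p_j)/W\quad(j\in V).
\]
By~\eqref{eq:monotone}, for all $j\in N$ and $c\in X$,
\begin{equation}
\label{eq:compare}
\tfrac12\varphi(-p_j)\le\varphi\bigl(-\pi(A_j+c)\bigr)\le\varphi(-p_j).
\end{equation}
In particular, $kW\le2\Psi$.
For $y\in V$, let $z_y$ be the largest $z\in[0,1]$ such that
\begin{equation}
\label{eq:choresthreshold}
\sum_{c\in X}w\bigl(\{j\in V:a(y,A_j+c)<z\}\bigr)\le8.
\end{equation}
It exists for the same reason as before.
Let
\[
\Gamma_c(y)\coloneqq\{j\in V:a(y,A_j+c)\le z_y\}.
\]
If some $z_y$ equals~$1$, then~\eqref{eq:loop} gives a rainbow cycle of length one.
Otherwise, maximality gives $\sum_c w(\Gamma_c(y))>8$ for all $y\in V$, and Lemma~\ref{lem:rainbow} provides a rainbow cycle.

Let $J\subseteq V$ be its vertex set.
For $j\in J$, let $e_j$ be the color of the edge entering~$j$, and put $S_j\coloneqq A_j+e_j$.
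The rainbow cycle is a cycle of the digraph in Lemma~\ref{lem:lower}.
We apply that lemma, adding $\gamma\le0$ to the payments and rotating on a set $C\subseteq J$.
Let $\ell=|C|$.

\medskip\noindent\textbf{Bounding the potential.}
By~\eqref{eq:lowerDelta}, adding $\gamma$ lowers each safe payment by at most~$1$.
If $j\notin V$, then $\pi(A_j+c)\ge p_j\ge1$, so the term of $(j,c)$ remains~$1$.
If $j\in V$, the term at most doubles, and it changes only if $a(y,A_j+c)<z_y$ for some $y\in C$.
By~\eqref{eq:compare} and~\eqref{eq:choresthreshold}, the potential increases by at most $8\ell W\le(16\ell/k)\Psi$.

The rotation leaves the function $\pi'$ unchanged, removes chores from~$X$, and adds chores to bundles.
By~\eqref{eq:monotone}, it does not increase~$\Psi$.
An enlarged bundle receives the payment $\pi'(S_j)\le\pi(S_j)\le p_j+1<2\le R$.
So all payments remain at most~$R$.

Finally, consider the last round just before its rotation, when $X$ is still non-empty.
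By~\eqref{eq:product}, we have $\Psi\le n^2\cdot n^{16}$ at this moment.
Hence $\pi'(A_j+c)\ge-18\log n$ for all $j\in N$ and $c\in X$.
Each final payment is either of the form $\pi'(A_j+c)$, or equals $p'_j\ge\pi'(A_j+c)-1$.
All final payments thus lie in $[-1-18\log n,\,R]$.
\end{proof}

\subsection{Completing the Proof}

Allocate $M_0$ using Theorem~\ref{thm:additive}, which gives an envy-free outcome of spread at most~$1$.
By Proposition~\ref{prop:abundant}, we reach an outcome of spread at most $2$ with fewer than $n$ goods and fewer than $n$ chores unallocated.
If goods remain, Proposition~\ref{prop:goods} allocates them and adds $9\log n$ to the bound on the spread.
If chores remain, Proposition~\ref{prop:chores} allocates them and adds $1+18\log n$.
Shifting the smallest payment to $0$ gives the three bounds of Theorem~\ref{thm:main}.

Additivity on $M_0$ was used only to get started.
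For arbitrary utilities on~$M_0$, an envy-free outcome on $M_0$ of spread at most $R$, where $R\ge1$, yields in the same way a complete one of spread at most $R+2+27\log n$.

\section{Polynomial-Time Computation}
\label{sec:polytime}

We assume that value queries return rational numbers.
Running time is measured in $n$, $|M|$ and the maximum bit length of a value.
The only step that is not already explicit is the choice of a rainbow cycle.

\begin{lemma}
\label{lem:rainbow-algorithm}
For rational weights, the cycle in Lemma~\ref{lem:rainbow} can be found deterministically in time polynomial in $|V|$, $k$ and the bit length of the weights.
\end{lemma}

\begin{proof}
Recurrence~\eqref{eq:game} gives all values $r_t(x,z)$, which are integer multiples of $k^{-t}$, together with optimal moves.
Find $x$ and $z$ with $r_T(x,z)+r_T(z,x)>5/4$.
Let $Y$ be the number of the three events in the proof of Lemma~\ref{lem:rainbow} that occur, so that $\mathbb{E}[Y]>2$.
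Fix $b_1,\dots,b_{2T}$ one at a time, each time maximizing the conditional expectation of~$Y$.
At the end $Y=3$, and the cycle and its colors are read off as in that proof.

It remains to compute the conditional probabilities given a prefix of the sequence.
For each game, the probability is $1$ if the game is already won, and is otherwise an entry of the table~$r$.
For the parking event, we count the valid completions by dynamic programming over $h=1,\dots,k$.
The state is the number of unfixed entries that are at most~$h$.
A transition chooses which further entries equal~$h$, and so contributes a binomial coefficient.
A state is discarded if, together with the prefix, it has more than $h$ entries that are at most~$h$.
All counts are at most $k^{2T}$.
\end{proof}

Every round in Section~\ref{sec:main} allocates at least one item, so there are at most $|M|$ rounds.
A round queries only the sets $A_j$ and $A_j+e$.
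Distances and gaps come from a shortest-path computation.
Each threshold is either $1$ or one of the gaps, so it can be found by sorting.
The cycles in Lemmas~\ref{lem:rotate}--\ref{lem:lower} are found by breadth-first search.

The numbers involved stay short.
Every payment is an integer combination of $1$, the initial payments, and the polynomially many queried values, so the payments have a common denominator of polynomial bit length.
Their absolute values are $O(\log n)$, and so the values of $\varphi$ are integers bounded by a polynomial in~$n$.
This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:partial}.

\section{Discussion}

For objective goods and chores with arbitrary utilities, the worst-case subsidy per agent lies between $1$ and $O(\log n)$, and the upper bound is attained efficiently.
We have not tried to optimize the constants.

The main open problem is whether a constant, or even one dollar, suffices.
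By Theorem~\ref{thm:partial}, one dollar is enough for all but fewer than $n$ items of each kind.
Our analysis charges $O(1/k)$ for an item placed when $k$ items remain, and these charges form a harmonic sum.
Avoiding this sum seems to require placing the last items jointly.

A second problem is to treat non-additive items on whose sign the agents disagree.
We use the common sign in~\eqref{eq:monotone}, to know in which direction an item moves the payment of a bundle.
Does a polylogarithmic subsidy per agent suffice for all doubly monotone utilities?

\end{document}
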